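\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\cone}{\mathsf C}
\newcommand{\rr}{\mathsf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}{\hat\imath}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Inverse of the Gaussian multiplicative chaos:\\ welding a quantum disk to an arbitrary weldable disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

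\begin{document}
\maketitle

\begin{abstract}
Let $\psi$ be the inverse of the circle homeomorphism defined by Gaussian multiplicative chaos with parameter $\gamma<\sqrt2$. We prove that for every conformal welding $h$, with no regularity assumed of its curve, $\psi\circ h$ is almost surely a conformal welding. We also prove that, for an arbitrary circle homeomorphism $h$, the map $\psi\circ h$ almost surely has a welding with H\"older Riemann maps if and only if $h$ has one. This equivalence fails at $\gamma=\sqrt2$. The existence and uniqueness theorem of Binder and Kojar is the case where $h$ comes from an independent chaos and both parameters are below $0.1818$. The main tool is a multipoint estimate for $\psi$ that holds in the whole subcritical range.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Introduction}

A Jordan curve $\Gamma\subset\C$ has two Riemann maps: $f_+$ from the disk $\D$ to its interior, and $f_-$ from the exterior disk $\D^*$ to its exterior. Both extend to the circle $\T$, and the homeomorphism $h=f_+^{-1}\circ f_-$ of $\T$ is called a \emph{welding}. We call $h$ a \emph{H\"older welding} if $\Gamma$ can be chosen so that $f_+$ and $f_-$ are H\"older continuous on $\T$. No simple regularity condition describes these classes. There are bi-H\"older homeomorphisms that are not weldings \cite{Oi}, while all log-singular homeomorphisms are weldings \cite{Bi}. Weldings are also far from closed under composition: every circle homeomorphism is a composition of two of them \cite{Ro}.

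Astala, Jones, Kupiainen and Saksman \cite{AJKS} glued a disk whose boundary length is a Gaussian multiplicative chaos (GMC) to a disk with ordinary arc length, for all $\gamma<\sqrt2$. They also welded the composition of two independent chaos homeomorphisms in the order that does not match the two lengths. Matching two independent chaos lengths involves the \emph{inverse} of the chaos. For equal parameters this problem is solved by Sheffield's quantum zipper \cite{Sh}. See \cite{AHS} for loops, \cite{FS} for the formulation with circle homeomorphisms, and \cite{HP} for the critical case. For unequal parameters, Binder and Kojar \cite{BK} obtained a unique H\"older welding when both parameters are below $0.1818$. Kupiainen, McAuley and Saksman \cite{KMS} did so for parameters below an unspecified small constant.

In these works the second disk is flat or carries another chaos, and the proofs use its structure. Here we assume only that it can be welded to a flat disk.

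\paragraph{Inverse measure and homeomorphism.}
Let $\tau$ be the GMC with parameter $\gamma\in(0,\sqrt2)$ of the Gaussian field on the circle with covariance $-\log|z-z'|$. Identify $\T$ with $\mathbb R/\mathbb Z$ and put
\[
T=\tau(\T),\qquad \phi(y)=\tau([0,y])/T,\qquad \psi=\phi^{-1}.
\]
Let $\nu$ be a probability measure on $\T$ with full support and no atoms, and let $h(y)=\nu([0,y])$. Gluing $\nu$ isometrically to arc length is the welding problem for $h$. Gluing it to $\tau/T$ is the welding problem for $\psi\circ h$.

\section{Main results and overview}

All circle homeomorphisms preserve orientation, and we normalize $f_-(\infty)=\infty$.

\begin{theorem}\label{thm:main}
For each $\gamma\in(0,\sqrt2)$ there is $\alpha>0$ with the following property. Let $h=f_+^{-1}\circ f_-$ be any welding. Then almost surely $\psi\circ h$ is a welding $g_+^{-1}\circ g_-$, and for a finite random constant $C$,
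\begin{equation}\label{eq:main}
\diam g_-(I)\le C\,(\diam f_-(I))^{\alpha}\qquad\text{for all arcs } I\subset\T .
\end{equation}
If $f_-$ is H\"older continuous then so is $g_-$, and if $f_+$ is H\"older continuous then so is $g_+$. In either case the solution is unique up to a M\"obius map.
\end{theorem}

The curve of $h$ may, for example, have positive area or be non-removable. For H\"older weldings the hypothesis is also necessary.

\begin{theorem}\label{thm:iff}
Let $\gamma\in(0,\sqrt2)$ and let $h$ be any circle homeomorphism. The following are equivalent:
\begin{enumerate}
\item[(i)] $h$ is a H\"older welding;
\item[(ii)] $\psi\circ h$ is almost surely a H\"older welding;
\item[(iii)] $\psi\circ h$ is a H\"older welding with positive probability.
\end{enumerate}
\end{theorem}

By conditioning, $h$ may be random and independent of $\tau$. One special case is the setting of \cite{BK,KMS}.

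\begin{corollary}\label{cor:two}
Let $\phi_+,\phi_-$ come from independent chaos measures with parameters $\gamma_+,\gamma_-\in(0,\sqrt2)$. Then $\phi_+^{-1}\circ\phi_-$ is almost surely a H\"older welding, and the solution is unique up to a M\"obius map.
\end{corollary}

\begin{remark}
The range of $\gamma$ in Theorem \ref{thm:iff} is optimal. H\"older weldings are bi-H\"older, by (C3) below. The critical chaos is carried by a set of Hausdorff dimension zero \cite{BKNSW}, so its distribution function is not H\"older. Hence at $\gamma=\sqrt2$ the implication from (i) to (iii) fails for $h=\mathrm{id}$.
\end{remark}

We do not prove the converse of Theorem \ref{thm:main} for weldings that are not H\"older. We also do not treat continuity in the parameters, which is part of the statement in \cite{BK}.

\subsection{Overview}
We start from the curve $\Gamma$ of $h$ and change the conformal structure inside it. As in \cite{AJKS}, following Lehto, we look for many annuli of controlled modulus around each point, and uniqueness comes from \cite{JS}. Our annuli are round annuli centred on $\Gamma$. Since $\Gamma$ can cross such an annulus many times, one annulus involves $\psi$ at many unrelated places. We therefore need a multipoint estimate for $\psi$ with no restriction on the geometry of the points. Multipoint moments of the inverse were studied earlier in \cite{BK2}; the estimate here is proved by a different method.
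\begin{itemize}
\item In Part \ref{part:weld} we call a $b$-adic arc \emph{bad} if $\psi$ distorts it strongly. We state two deviation estimates and deduce the main results from them.
\item In Part \ref{part:dev} we prove these estimates. Each arc in a separated set is bad at a cost $Cb^{-1-\epsilon}$. This beats the branching number $b$, so the bad arcs behave like a subcritical percolation on a tree.
\item Part \ref{part:app} contains open problems and two auxiliary lemmas.
\end{itemize}

\section{Notations}

We write $\beta=\gamma^2/2<1$. Constants $c,C$ depend only on $\gamma$ unless stated otherwise. The distance on $\T$ is $d$, the length of an arc $I$ is $|I|$, and $kI$ is the concentric arc of length $\min(k|I|,1)$. Dyadic and $b$-adic arcs are half-open.

\subsection{White noise expansion on the unit circle}
We use the construction of \cite[Section 3]{AJKS}, parametrized by arcs. On the space of open arcs of $\T$, with centre $u$ and length $l\in(0,1)$, put
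\[
\m=\frac{\pi^2\,du\,dl}{4\sin^2(\pi l/2)}=\big(l^{-2}+O(1)\big)\,du\,dl .
\]
Let $W$ be white noise with intensity $\m$. Let $\cone(y)$ be the set of arcs containing $y$, and $\cone_r(y)$ the set of those with length at least $r$. Put
\[
X_r(y)=W(\cone_r(y)),\qquad \sigma^2(r)=\m(\cone_r(y))=\log\tfrac1r+O(1),\qquad
\tau=\lim_{r\to0}e^{\gamma X_r(y)-\beta\sigma^2(r)}dy .
\]
The limiting covariance is $-\log|z-z'|+2\log2$. The added constant does not affect $\phi$. We also set
\[
H(y,r)=\log r+\gamma X_r(y)-\beta\sigma^2(r).
\]
We use three standard facts; see \cite[Theorem 3.7]{AJKS} and \cite{RV,BP}.
\begin{itemize}
\item[(G1)] Almost surely $\phi$ and $\psi$ are H\"older homeomorphisms.
\item[(G2)] Let $I^\circ$ be the middle third of an arc $I$. Let $|I^\circ|Y_I$ be the mass of $I^\circ$ for the chaos built only from arcs shorter than $|I^\circ|$. Then $Y_I$ depends only on the noise on arcs contained in $I$, $\E Y_I=1$, and $\sup_I\E Y_I^{-p}<\infty$ for all $p>0$. The uniformity follows from scaling and Kahane's inequality. By definition, $\tau(I^\circ)/Y_I$ lies between the infimum and the supremum of $e^{H(y,|I^\circ|)}$ over $y\in I^\circ$.
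\item[(G3)] (Girsanov.) For $F\ge0$, integrating over distinct points,
\[
\E\int F(y,W)\,\tau(dy_1)\cdots\tau(dy_n)=\int\E_y[F]\,dy,
\]
where $\E_y[F]=e^{\gamma^2\sum_{i<j}\m(\cone(y_i)\cap\cone(y_j))}\,\E F\big(y,W+\gamma\sum_j\one_{\cone(y_j)}\m\big)$.
\end{itemize}

\subsection{Energies and conformal maps}
For $u$ on $\C$, for $v$ on $\T$ and for a circle homeomorphism $\chi$, put
\[
\mathcal D(u)=\int_\C|\nabla u|^2,\qquad \En(v)=\iint\frac{(v(y)-v(y'))^2}{d(y,y')^2}\,dy\,dy',\qquad \En_\chi(v)=\En(v\circ\chi^{-1}).
\]
\begin{itemize}
\item[(C1)] $\En(v)$ is comparable to the Dirichlet integral of the harmonic extension of $v$, and to $\sum|n||\hat v(n)|^2$. Hence $|\int v\,dw|\le C\En(v)^{1/2}\En(w)^{1/2}$ if $v,w$ are continuous and $w$ has bounded variation.
\item[(C2)] Let $u\in W^{1,2}_{loc}(\C)$ be continuous, equal to $1$ on a continuum $E$ and to $0$ on a continuum $E'$. Let $\Delta=\dist(E,E')/\min(\diam E,\diam E')$. Then $\mathcal D(u)\ge c/\log(2+\Delta)$ and $\mathcal D(u)\ge c\log(1/\Delta)$ \cite[Section 7]{Vu}.
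\item[(C3)] If $g(z)=z+O(1/z)$ maps $\D^*$ conformally onto the exterior of a Jordan curve, then $|g|\le2$ on $\T$ and $\diam g(I)\ge c|I|^2$ for every arc $I$. The last bound holds for any Riemann map of a Jordan domain, with $c$ depending on the map \cite[Chapter 9]{Po}.
\item[(C4)] Suppose one Riemann map of $\Gamma$ is H\"older continuous. Then $\Gamma$ has zero area, and a continuous function on $\C$ with finite Dirichlet integral off $\Gamma$ lies in $W^{1,2}_{loc}(\C)$. Moreover $\Gamma$ is conformally removable, so its welding determines it up to a M\"obius map. See \cite{JS} and \cite[Corollary 2.5]{AJKS}.
\end{itemize}

\part{Welding solution for the inverse}\label{part:weld}

\section{Conformal welding and the energy condition}

The next lemma takes the place of Lehto's theorem. It needs no extension of $\psi$ to the disk.

Let $h_0=f_+^{-1}\circ f_-$ be a welding and $\Omega=f_+(\D)$. Let $\theta_n$ be bi-Lipschitz circle homeomorphisms such that $\theta_n\circ h_0$ converges uniformly to a homeomorphism $h_1$. For continuous $u\in W^{1,2}_{loc}(\C)$ put
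\[
\mathcal F(u)=\int_{\C\setminus\Omega}|\nabla u|^2+\limsup_{n\to\infty}\En_{\theta_n}(u\circ f_+).
\]
For closed arcs $I,I'$ let $\mathcal F(I,I')$ be the infimum of $\mathcal F(u)$ over those $u$ with $u\circ f_-=1$ on $I$ and $u\circ f_-=0$ on $I'$. Let $\varepsilon(I)=\inf\{\mathcal F(I,I'):|I'|=1/2\}$.

\begin{lemma}\label{lem:compact}
Assume that
\begin{enumerate}
\item[(a)] any two distinct points of $\T$ are interior to arcs $I,I'$ with $\mathcal F(I,I')<\infty$;
\item[(b)] $\varepsilon(I)\to0$ uniformly as $|I|\to0$.
\end{enumerate}
Then $h_1$ is a welding $g_+^{-1}\circ g_-$ with $\diam g_-(I)\le Ce^{-c/\varepsilon(I)}$. The constants are absolute.
\end{lemma}

\begin{proof}
Extend $\theta_n$ radially to $\D$. Let $F_n$ be a quasiconformal map of $\C$ whose Beltrami coefficient is that of $\theta_n\circ f_+^{-1}$ in $\Omega$, and is zero elsewhere. Then
\[
g_{+,n}=F_n\circ f_+\circ\theta_n^{-1},\qquad g_{-,n}=F_n\circ f_-
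\]
are conformal and weld $\theta_n\circ h_0$. Normalize so that $g_{-,n}(z)=z+O(1/z)$.

Given $u$, let $u_n$ equal $u\circ F_n^{-1}$ outside $F_n(\Omega)$, and let it be harmonic in $F_n(\Omega)$ with the same boundary values. The difference $u_n-u\circ F_n^{-1}$ is continuous, vanishes off $F_n(\Omega)$, and has finite Dirichlet integral in $F_n(\Omega)$. So it lies in $W_0^{1,2}(F_n(\Omega))$, and $u_n\in W^{1,2}_{loc}(\C)$. The differential of $F_n$ is conformal almost everywhere off $\Omega$, and $u_n\circ g_{+,n}=u\circ f_+\circ\theta_n^{-1}$ on $\T$. By (C1),
\begin{equation}\label{eq:un}
\limsup_n\mathcal D(u_n)\le C\mathcal F(u).
\end{equation}

With (C2) and (C3) this gives $\limsup_n\diam g_{-,n}(I)\le Ce^{-c/\varepsilon(I)}$. By (b), the maps $g_{-,n}$ are equicontinuous on $\T$. Along a subsequence they converge uniformly on $\T$, and so do the maps $g_{+,n}=g_{-,n}\circ(\theta_n\circ h_0)^{-1}$. By the maximum principle the convergence holds on the closed disks. The limits satisfy $g_+\circ h_1=g_-$ on $\T$, and $g_-$ is conformal in $\D^*$.

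Suppose $g_-(y)=g_-(y')$ with $y\ne y'$, and take $I,I'$ as in (a). The continua $g_{-,n}(I)$ and $g_{-,n}(I')$ have diameters bounded below, by (C3), and their distance tends to zero. This contradicts (C2) and \eqref{eq:un}. Thus $g_-(\T)$ is a Jordan curve. By the argument principle, $g_+$ maps $\D$ conformally onto its interior.
\end{proof}

\section{Definition of the bad arcs and the annuli}

\subsection{Bad arcs}
Let $b=2^R$ with an integer $R\ge10$. A \emph{vertex} is a $b$-adic arc $Q$ of length $b^{-n}$ with $n\ge1$; we call $n$ its level. Its parent is $\hat Q$. A \emph{path} is a sequence of vertices, each a child of the previous one.

Two vertices $Q,Q'$ are \emph{neighbours} if one is the parent of the other, or if they have the same level and $d(Q,Q')<10|\hat Q|$. A set of vertices is \emph{separated} if no two distinct members of the same level are neighbours.

A vertex $Q$ of level at least $2$ is \emph{bad} if
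\[
|\psi(3Q)|>|\psi(J)|
\]
for one of the two arcs $J$ of length $|\hat Q|/2$ adjacent to $3Q$. All other vertices are \emph{good}. A set of vertices is bad if all its members are bad. The following is proved in Sections \ref{sec:multi} and \ref{sec:gaps}.

\begin{theorem}[Multipoint estimate]\label{thm:multi}
There are $\epsilon,C_0>0$, depending only on $\gamma$, such that for all $R\ge10$, all $T_0\ge1$ and every finite separated set $\mathcal S$,
\[
\Prob(T<T_0,\ \mathcal S\text{ is bad})\le T_0\,\big(C_0b^{-1-\epsilon}\big)^{|\mathcal S|}.
\]
\end{theorem}

Until Section \ref{sec:multi} we fix $b$ so large that $q:=C_0b^{-1-\epsilon}\le1/(4b)$. We write $\E_0[F]=T_0^{-1}\E[F\one_{T<T_0}]$, and define $\Prob_0$ in the same way. No constant will depend on $T_0$. A statement that holds $\Prob_0$-almost everywhere for every $T_0$ holds almost surely.

Let $\mathcal B^\uparrow(Q)$ be the maximal run of bad vertices $Q,\hat Q,\dots$; it is empty if $Q$ is good. Let $\mathcal B^\downarrow(Q)$ be the set of $Q'\subsetneq Q$ such that all vertices $Q''$ with $Q'\subset Q''\subsetneq Q$ are bad. Put
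\[
\mathcal B(Q)=\mathcal B^\uparrow(Q)\cup\mathcal B^\downarrow(Q),\qquad n_Q=1+|\mathcal B(Q)|.
\]

\begin{lemma}\label{lem:cluster}
For each $A\ge1$ and each $Q$ there is a deterministic family $\mathfrak S(Q)$ of finite separated sets with $\sum_{\mathcal S\in\mathfrak S(Q)}(2q)^{|\mathcal S|}\le C_A$ and the following property. Almost surely $n_Q<\infty$, and $\mathcal B(Q)$ contains some $\mathcal S\in\mathfrak S(Q)$ with $n_Q^A\le C_A2^{|\mathcal S|}$. In particular, $\E_0n_Q^A\le C_A$.
\end{lemma}

\begin{proof}
Paths are separated, and $b^D$ paths of $D$ vertices start at a child of $Q$. Since $(bq)^D\to0$, the set $\mathcal B(Q)$ is almost surely finite.

Let $K=\lceil2AR\rceil+2$. The family consists of the empty set, the paths whose lowest vertex is $Q$, and the sets built as follows. Choose $k\le K$ proper descendants $Q_1,\dots,Q_k$ of $Q$ of a common level. The first path ascends from $Q_1$ to a child of $Q$. For $i\ge2$, the $i$th path ascends from $Q_i$. It stops just before the first vertex that equals, or is a same-level neighbour of, a vertex containing one of $Q_1,\dots,Q_{i-1}$. These paths are disjoint, and their union is separated.

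Suppose the $i$th path has $d_i$ vertices. For $i\ge2$, the vertex $Q_i$ then lies within $12b^{d_i+1}|Q_1|$ of an earlier $Q_j$. So there are $b^{d_1}$ choices for $Q_1$, and at most $CKb^{d_i+1}$ choices for $Q_i$. Since $2qb\le1/2$, the sum over the family is bounded.

Put $n=n_Q$ and $D=\lceil A\log_2n\rceil$. For bounded $n$ take $\mathcal S=\emptyset$, so assume $n$ is large. If $\mathcal B^\uparrow(Q)$ or $\mathcal B^\downarrow(Q)$ contains a path of $D$ vertices, we can take a single path. Otherwise some level of $\mathcal B^\downarrow(Q)$ has at least $n/(2D)$ vertices. Among them choose $Q_1,\dots,Q_K$ at mutual distances at least $\sqrt n\,|Q_1|$. Then $d_i\ge\frac12\log_bn-2$ for $i\ge2$, so the resulting set has at least $A\log_2n$ members.

The moment bound now follows from Theorem \ref{thm:multi}.
\end{proof}

\subsection{Boundary energy}
Let $v$ be continuous on $\T$. Let $U_Q$ be numbers such that $U_Q\to v(s)$ whenever $Q$ shrinks to $s$. Put $o_Q=\max|U_Q-U_{Q'}|$, taken over the neighbours $Q'$ of $Q$.

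For a homeomorphism $\chi$, let $\Lambda_\chi$ be the pull-back of $d(y,y')^{-2}dy\,dy'$ under $\chi\times\chi$. For vertices $Q\subset P$ put
\[
\rr_\chi(Q,P)=\frac{|\chi(Q)|}{d\big(\chi(Q),\chi(\T\setminus3P)\big)} .
\]
Direct integration gives
\begin{equation}\label{eq:Lambda}
\Lambda_\chi\big(Q\times(\T\setminus3P)\big)\le2\log\big(1+\rr_\chi(Q,P)\big).
\end{equation}

Put $P^*=3\hat P\setminus3P$. The sets $P\times P^*$ partition the off-diagonal pairs, and their union over one level is symmetric. Let $\En_\chi^m(v)$ be the part of $\En_\chi(v)=\iint(v(s)-v(t))^2d\Lambda_\chi$ that comes from $P$ of level at least $m$. Let $(s,t)\in P\times P^*$, and let $P'\ni t$ have the level of $P$. Then $P'$ is a neighbour of $P$, so
\[
|v(s)-v(t)|\le\sum_{s\in Q\subset P}o_Q+\sum_{t\in Q\subset P'}o_Q .
\]
Suppose weights $\mathsf a(Q,P)>0$ satisfy $\sum_{Q:\,s\in Q\subset P}1/\mathsf a(Q,P)\le C$ for all $s$ and $P$. Symmetry and Cauchy--Schwarz then give
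\begin{equation}\label{eq:weights}
\En^m_\chi(v)\le C\sum_{\mathrm{level}(Q)\ge m}o_Q^2\sum_{P\supset Q}\mathsf a(Q,P)\,\Lambda_\chi(Q\times P^*).
\end{equation}

\begin{lemma}\label{lem:energy}
Almost surely, for all such $v$ and $(U_Q)$, we have $\En_\psi(v)\le C\sum_Qn_Q^3o_Q^2$.
\end{lemma}

\begin{proof}
Let $\nu(Q,P)$ be the number of good vertices $Q'$ with $Q\subset Q'\subsetneq P$. For such a $Q'$, both arcs $J$ in the definition of badness lie in $3\hat Q'$. Hence $\psi(3\hat Q')$ contains $3\psi(3Q')$. Iterating,
\begin{equation}\label{eq:decay}
\rr_\psi(Q,P)\le3^{1-\nu(Q,P)}\qquad\text{if }\nu(Q,P)\ge1 .
\end{equation}

The arc $Q$ is a union of at most $bn_Q$ good proper descendants. By \eqref{eq:decay}, the image of each is no longer than its distance to $\psi(\T\setminus3Q)$. Add these images one at a time to the shorter component of $\psi(3Q\setminus Q)$. Each addition at most doubles the length, so
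\begin{equation}\label{eq:rQQ}
1+\rr_\psi(Q,Q)\le2^{bn_Q}.
\end{equation}

Take $\mathsf a(Q,P)=(1+\nu(Q,P))^2(1+|\mathcal B^\uparrow(Q)|)^2$. As $Q$ descends from $P$, each step increases $\nu$, or leaves $\nu$ unchanged and increases $|\mathcal B^\uparrow|$. So these weights are admissible in \eqref{eq:weights}. Group the $P\supset Q$ by the value of $\nu(Q,P)$. The sets $P^*$ in one group are disjoint and avoid $3P_0$, where $P_0$ is the smallest member of the group. By \eqref{eq:Lambda}, \eqref{eq:decay} and \eqref{eq:rQQ}, the inner sum in \eqref{eq:weights} is at most
\[
Cn_Q^2\Big(n_Q+\sum_{\nu\ge1}(1+\nu)^23^{-\nu}\Big)\le Cn_Q^3 . \qedhere
\]
\end{proof}

Let $\psi_n$ agree with $\psi$ at the points $jb^{-n}$ and be linear in between. Put $\chi_n=\psi_n^{-1}\circ\psi$. Then $\psi_n\to\psi$ and $\chi_n\to\mathrm{id}$ uniformly. Also put $z_Q=(1-|Q|)e^{2\pi is_Q}\in\D$, where $s_Q$ is the midpoint of $Q$. Neighbours give points at bounded hyperbolic distance. Distinct vertices give points whose hyperbolic distance is bounded below.

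\begin{lemma}\label{lem:approx}
Let $v$ be deterministic and continuous, with $\En(v)<\infty$. Then $\E_0\En_\psi(v)\le C\En(v)$. Moreover $\En_{\psi_n}(v)\to\En_\psi(v)$ and $\En_{\chi_n}(v)\to\En(v)$ in probability.
\end{lemma}

\begin{proof}
Let $U_Q$ be the harmonic extension of $v$ evaluated at $z_Q$. The mean value property for its gradient gives $\sum o_Q^2\le C\En(v)$.

Write $k(Q,P)$ for the difference of levels, and put
\[
\Theta_Q=\log\Big(2+\sup_{P\supset Q}2^{k(Q,P)/2}\,\rr_\psi(Q,P)\Big).
\]
For the ancestor $P$ with $k(Q,P)=k$, Theorem \ref{thm:multi} gives $\Prob_0(\nu(Q,P)\le k/2)\le2^kq^{k/2}\le2^{-k}$. Let $k^*$ be the largest $k$ for which this event occurs. By \eqref{eq:decay} and \eqref{eq:rQQ}, $\Theta_Q\le C(n_Q+k^*)$. Hence $\E_0\Theta_Q^4\le C$.

Let $\chi$ be $\psi_n$ or $\chi_n$. If $Q$ has level at most $n$, then $\rr_\chi(Q,P)$ equals $\rr_\psi(Q,P)$ or $\rr_{\mathrm{id}}(Q,P)$. Note that $\rr_{\mathrm{id}}(Q,P)\le b^{-k(Q,P)}$.

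Otherwise let $Q_n$ be the level-$n$ ancestor of $Q$. Let $\Theta'$ be the sum of $\Theta$ over the three level-$n$ vertices in $3Q_n$. The three slopes of $\psi_n$ on $3Q_n$ differ by a factor of at most $e^{\Theta'}$. So for $P\subset Q_n$,
\[
\rr_{\psi_n}(Q,P)\le e^{\Theta'}\rr_{\mathrm{id}}(Q,P),\qquad \rr_{\chi_n}(Q,P)\le e^{\Theta'}\rr_\psi(Q,P).
\]
For $P\supset Q_n$ we have $\rr_\chi(Q,P)\le\min\{\rr_\chi(Q,Q_n),\rr_\chi(Q_n,P)\}$.

In every case $\rr_\chi(Q,P)\le e^{\Theta}2^{-k(Q,P)/4}$, where $\Theta$ does not depend on $P$ and $\E_0\Theta^4\le C$. Use \eqref{eq:weights} with $\mathsf a=(1+k)^2$. By \eqref{eq:Lambda}, the inner sum is at most $C(1+\Theta)^4$. Therefore
\[
\E_0\En_\chi^m(v)\le C\sum_{\mathrm{level}(Q)\ge m}o_Q^2\qquad\text{for }\chi\in\{\psi,\psi_n,\chi_n,\mathrm{id}\},
\]
uniformly in $n$. Taking $m=1$ gives the first claim.

The right side tends to zero as $m\to\infty$. For fixed $m$, the rest of the energy is an integral over finitely many rectangles away from the diagonal. It converges as $n\to\infty$, because $v\circ\psi_n^{-1}$ and $v\circ\chi_n^{-1}$ converge uniformly. This gives the second claim.
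\end{proof}

\subsection{The annuli}
Let $\Gamma$ be any Jordan curve of diameter $1$, with interior Riemann map $f_+$. For $x\in\Gamma$ put
\[
\zeta_Q=f_+(z_Q),\qquad \delta_Q=\dist(\zeta_Q,\Gamma),\qquad \rho_x(Q)=-\log|\zeta_Q-x| .
\]
By Koebe's theorem there is an integer $L_0\ge1$ such that, for all neighbours $Q,Q'$, all $x\in\Gamma$ and all $r>0$,
\begin{equation}\label{eq:koebe}
|\rho_x(Q)-\rho_x(Q')|\le L_0,\qquad |\zeta_Q-\zeta_{Q'}|\le C\delta_Q,\qquad \sum_{\zeta_P\in B(x,r)}\delta_P^2\le Cr^2 .
\end{equation}
The last bound holds because the disks $B(\zeta_P,c\delta_P)$ are disjoint. The constants do not depend on $\Gamma$, and \eqref{eq:koebe} is the only information about $\Gamma$ that the estimates use. Define
\[
\mathcal K(x,k)=e^{2k}\sum_{|\rho_x(Q)-k|\le2L_0}n_Q^3\delta_Q^2 .
\]
The following is proved in Section \ref{sec:annuli}.

\begin{theorem}[Good annuli]\label{thm:annuli}
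There are $M,\eta>0$, depending only on $\gamma$, with the following property. For every $\Gamma$, almost surely there is $n_0$ such that for all $n\ge n_0$ and all $x\in\Gamma$,
\[
\#\{1\le k\le n:\ \mathcal K(x,k)\le M\}\ge\eta n .
\]
\end{theorem}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Scale so that $\diam\Gamma=1$. Define the Lipschitz functions
\[
u_{x,k}(z)=\min\big\{1,\max\{0,-\log|z-x|-k\}\big\}.
\]
Fix a countable dense subset of $\Gamma$. Consider the averages $u=|\mathcal I|^{-1}\sum_{k\in\mathcal I}u_{x,k}$, with $x$ in this subset and $\mathcal I\subset\mathbb N$ finite and nonempty. They form a countable deterministic family, and $\En(u\circ f_+)\le C\mathcal D(u)<\infty$ for each of them. By Lemma \ref{lem:approx}, along a deterministic subsequence, almost surely
\[
\En_{\psi_n}(u\circ f_+)\to\En_\psi(u\circ f_+)<\infty
\]
for every $u$ in the family. We apply Lemma \ref{lem:compact} along this subsequence, with $h_0=h$, $\theta_n=\psi_n$ and $h_1=\psi\circ h$. Single functions $u_{x,k}$ verify (a).

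For (b), let $I$ be a short arc. Pick $x\in f_-(I)$ in the dense subset, and put $n=\lfloor-\log\diam f_-(I)\rfloor-1$. Let $\mathcal I$ be the set of $k\in[\eta n/2,n]$ with $\mathcal K(x,k)\le M$. By Theorem \ref{thm:annuli}, $|\mathcal I|\ge\eta n/2$ once $I$ is short enough. The corresponding $u$ equals $1$ on $f_-(I)$ and vanishes outside $B(x,e^{-\eta n/2})$. Since $f_-^{-1}$ is uniformly continuous on $\Gamma$, the function $u\circ f_-$ vanishes on a half circle when $n$ is large.

We have $\mathcal D(u)=2\pi/|\mathcal I|$. Put $U_Q=u(\zeta_Q)$. By \eqref{eq:koebe}, the term $u_{x,k}$ contributes at most $Ce^k\delta_Q/|\mathcal I|$ to $o_Q$. It contributes nothing unless $|\rho_x(Q)-k|\le2L_0$, so boundedly many $k$ contribute for each $Q$. Lemma \ref{lem:energy} gives
\[
\En_\psi(u\circ f_+)\le C|\mathcal I|^{-2}\sum_{k\in\mathcal I}\mathcal K(x,k)\le C/n .
\]
So $\varepsilon(I)\le C/\log(1/\diam f_-(I))$ for all short arcs, with $C$ depending only on $\gamma$. Lemma \ref{lem:compact} gives the welding and \eqref{eq:main}.

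On $\T$ we have $g_+=g_-\circ h^{-1}\circ\phi$, so \eqref{eq:main} also gives
\[
\diam g_+(I)\le C\big(\diam f_+(\phi(I))\big)^\alpha .
\]
The H\"older statements follow from this, \eqref{eq:main} and (G1). Uniqueness follows from (C4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
Theorem \ref{thm:main} shows that (i) implies (ii), and (ii) implies (iii).

Assume (iii). Let $\mathcal G_0$ be the event that $\psi\circ h=g_+^{-1}\circ g_-$ is a H\"older welding. Normalize $g_-(z)=z+O(1/z)$. By (C4) the pair $g_\pm$ is unique. Hence $\mathcal G_0$ and $g_\pm$ are measurable, by the Lusin--Souslin theorem.

\emph{Averaging.} Let $I,I'$ be disjoint closed arcs. Let $\mathcal G\subset\mathcal G_0\cap\{T<T_0\}$ have positive probability. Suppose that on $\mathcal G$ we have a measurably chosen Lipschitz function $u:\C\to[0,1]$ with $\mathcal D(u)\le\mathsf e$, equal to $1$ on $g_-(I)$ and to $0$ on $g_-(I')$. Put
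\[
\tilde v=u\circ g_+\circ\psi,\qquad v=\E[\tilde v\mid\mathcal G].
\]
Then $\tilde v\circ h=u\circ g_-$, and $\En_\psi(\tilde v)+\En(\tilde v\circ h)\le C\mathsf e$. The function $v$ is deterministic and continuous. We have $v\circ h=1$ on $I$ and $v\circ h=0$ on $I'$. By convexity, $\En(v\circ h)\le C\mathsf e$.

The pairing $\int v\,dw$ is invariant under circle homeomorphisms (compare \cite{NS}). So for smooth $w$, (C1) and Lemma \ref{lem:approx} give
\[
\Big|\int v\,dw\Big|\le C\,\E\big[\En_\psi(\tilde v)^{1/2}\En_\psi(w)^{1/2}\mid\mathcal G\big]\le C\Big(\frac{\mathsf e\,T_0}{\Prob(\mathcal G)}\Big)^{1/2}\En(w)^{1/2}.
\]
By duality, $\En(v)\le C\mathsf e\,T_0/\Prob(\mathcal G)$.

We apply this to arcs with rational endpoints, in two ways. First, for any disjoint $I,I'$, a cutoff built from the distance to $g_-(I)$ has finite Dirichlet integral. So some $\mathcal G$ and $\mathsf e$ work, and we obtain $v$ with both energies finite.

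Second, fix one event $\mathcal G$ on which $g_-$ satisfies a fixed H\"older bound, and on which $|g_-(y)-g_-(y')|$ has a fixed positive lower bound for $d(y,y')\ge1/8$. Let $I$ be short and let $I'$ be the opposite half circle. A logarithmic cutoff gives $v$ with
\begin{equation}\label{eq:vsmall}
\En(v)+\En(v\circ h)\le C'/\log(1/|I|),
\end{equation}
where $C'$ does not depend on $I$.

\emph{Undoing $\psi$.} We now have countably many deterministic functions $v$. By Lemma \ref{lem:approx} we can fix a realization in $\mathcal G_0$ and a subsequence such that $\En_\psi(v)<\infty$ and $\En_{\chi_n}(v)\to\En(v)$ for all of them. Apply Lemma \ref{lem:compact} with $h_0=\psi\circ h$, $\theta_n=\psi_n^{-1}$ and $h_1=h$.

For each $v$, let $u$ be the bounded continuous function that is harmonic off $g_-(\T)$ and equals $v\circ h\circ g_-^{-1}$ on it. Its Dirichlet integrals on the two sides are comparable to $\En_\psi(v)$ and $\En(v\circ h)$. By (C4), $u\in W^{1,2}_{loc}(\C)$ and the curve has zero area. Since $u\circ g_+\circ\theta_n^{-1}=v\circ\chi_n^{-1}$, we get
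\[
\mathcal F(u)\le C\big(\En(v\circ h)+\En(v)\big).
\]
Thus (a) holds, and (b) holds by \eqref{eq:vsmall}. So $h=f_+^{-1}\circ f_-$ is a welding with $f_-$ H\"older continuous. Finally, $h^{-1}=g_-^{-1}\circ g_+\circ\psi$ is H\"older by (C3) and (G1). Hence $f_+=f_-\circ h^{-1}$ is H\"older too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Theorem \ref{thm:main} with $h=\mathrm{id}$ shows that $\phi_-^{-1}$ is almost surely a H\"older welding. Inverting the curve in a circle centred at an interior point shows that $\phi_-$ is one too. Condition on $\phi_-$ and apply Theorem \ref{thm:main} again.
\end{proof}

\part{Deviation estimates}\label{part:dev}

\section{The good annuli}\label{sec:annuli}

Here we prove Theorem \ref{thm:annuli} from Theorem \ref{thm:multi}. A union bound over all centres $x$ would be too expensive. We use instead that a bad path crossing many annuli nearly determines their centre.

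Let $L$ be a large integer and put $L_1=10L_0$. Let $\mathcal X_i$ be a maximal $e^{-iL}$-separated subset of $\Gamma$. Call $x\in\mathcal X_{i+1}$ a \emph{successor} of $x_i\in\mathcal X_i$ if $|x-x_i|\le2e^{-iL}$. Each point has at most $Ce^{2L}$ successors. For $x\in\mathcal X_{i+1}$ define the \emph{shell}
\[
\mathrm{Sh}_i(x)=\{Q:\ iL+L_1\le\rho_x(Q)\le(i+1)L-L_1\}.
\]
Let $\mathcal K'$ be defined like $\mathcal K$, with $3L_0$ in place of $2L_0$. Put $k_-=iL+2L_1$ and $k_+=(i+1)L-2L_1$. We say that $(i,x)$ \emph{fails} if $\mathcal K'(x,k)>M$ for all integers $k\in[k_-,k_+]$.

\begin{lemma}\label{lem:shell}
For suitable $L$ and $M$ there are deterministic weights $\pi_i(x,\mathcal S)\ge0$, supported on finite separated sets $\mathcal S\subset\mathrm{Sh}_i(x)$, such that almost surely
\begin{equation}\label{eq:fail}
\one\{(i,x)\text{ fails}\}\le\sum_{\mathcal S}\pi_i(x,\mathcal S)\one\{\mathcal S\text{ is bad}\},
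\end{equation}
and such that for every $x_i\in\mathcal X_i$,
\begin{equation}\label{eq:pisum}
\sum_{x\text{ successor of }x_i}\ \sum_{\mathcal S}\pi_i(x,\mathcal S)\,q^{|\mathcal S|}\le\frac1{64}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $(i,x)$ fails. We define weights for each of two cases and add them.

\emph{Case 1: for some $k\in[k_-,k_+]$, every $Q$ in the sum $\mathcal K'(x,k)$ has $\mathcal B(Q)\subset\mathrm{Sh}_i(x)$.} By Lemma \ref{lem:cluster} with $A=3$,
\[
1\le\frac{\mathcal K'(x,k)}M\le\frac CM\sum_{k=k_-}^{k_+}\ \sum_{|\rho_x(Q)-k|\le3L_0}e^{2k}\delta_Q^2\sum_{\substack{\mathcal S\in\mathfrak S(Q)\\ \mathcal S\subset\mathrm{Sh}_i(x)}}2^{|\mathcal S|}\one\{\mathcal S\text{ is bad}\}.
\]
This defines the weights. By \eqref{eq:koebe}, they contribute at most $CLe^{2L}/M$ to \eqref{eq:pisum}.

\emph{Case 2: there is no such $k$.} Then for each $k\in[k_-,k_+]$ there is a bad path with one end satisfying $|\rho_x-k|\le4L_0$ and the other end outside the shell. Call $k$ \emph{outer} if the second end can be taken with $\rho_x<iL+L_1$. Let $k^*$ be the largest outer $k$, or $k_--1$ if there is none. Consider the intervals
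\[
Z_1=[iL+L_1,\ k^*-L_1],\qquad Z_2=[k^*+L_1,\ (i+1)L-L_1].
\]
If $Z_1$ has length at least $L_1$, then $\rho_x$ crosses it along the path for $k^*$. If $Z_2$ has length at least $L_1$, then $\rho_x$ crosses it along the path for $k^*+1$. In these cases take a subpath $\mathcal S_j$ on which $\rho_x\in Z_j$, and whose ends have $\rho_x$ within $L_0$ of the two endpoints of $Z_j$. Otherwise put $\mathcal S_j=\emptyset$.

The set $\mathcal S_1\cup\mathcal S_2$ is bad, separated and contained in the shell. With $d_j=|\mathcal S_j|$, we have $d_1+d_2\ge L/L_0-C$. Give weight $1$ to each pair $(x,\mathcal S_1\cup\mathcal S_2)$ that has these geometric properties for some $k^*$.

To count such pairs, consider a path of $d$ vertices whose points $\zeta_Q$ lie in a given disk of radius $Cr$ centred on $\Gamma$, and form a set of diameter at least $cr$. By \eqref{eq:koebe}, one of its vertices has $\delta_Q\ge cr/d$, and the disk contains at most $Cd^2$ such vertices. At most $db^d$ paths of $d$ vertices pass through a given vertex. So there are at most $Cd^3b^d$ such paths.

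Fix $x_i$ and $k^*$. The count applies to $\mathcal S_1$ with $r=e^{-iL}$. One end of $\mathcal S_1$ locates $x$ to within $Ce^{-k^*}$; if $\mathcal S_1$ is empty, then $x_i$ already does. So the count applies to $\mathcal S_2$ with $r=e^{-k^*}$. One end of $\mathcal S_2$ then locates $x$ to within $Ce^{-(i+1)L}$; if $\mathcal S_2$ is empty, this is already known. That leaves boundedly many choices of $x$. Hence Case 2 contributes at most
\[
CL\sum_{d_1+d_2\ge L/L_0-C}(1+d_1)^3(1+d_2)^3(bq)^{d_1+d_2}
\]
to \eqref{eq:pisum}. This tends to zero as $L\to\infty$. Choose $L$ large, and then $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annuli}]
Let $x_0,\dots,x_n$ be a sequence of successors. Since $|x_{i+1}-x_n|\le4e^{-(i+1)L}$, we have $|\rho_{x_{i+1}}-\rho_{x_n}|\le1$ on $\mathrm{Sh}_i(x_{i+1})$. So different shells along the sequence are disjoint and contain no neighbours of each other. A union of separated sets, one from each shell, is therefore separated.

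Fix $\mathcal I\subset\{0,\dots,n-1\}$. Multiply \eqref{eq:fail} over $i\in\mathcal I$, apply Theorem \ref{thm:multi}, and sum over $x_n,x_{n-1},\dots,x_0$ in turn. The $\E_0$-expected number of sequences for which $(i,x_{i+1})$ fails for all $i\in\mathcal I$ is at most
\[
C\,64^{-|\mathcal I|}(Ce^{2L})^{n-|\mathcal I|}.
\]
Choose $\eta_0\le1/2$ with $(Ce^{2L})^{\eta_0}\le2$. The sum over all $\mathcal I$ with $|\mathcal I|\ge(1-\eta_0)n$ is at most $C2^n8^{-n}2^n=C2^{-n}$. By Borel--Cantelli, almost surely for large $n$, every sequence has at least $\eta_0n$ indices that do not fail.

For $x\in\Gamma$, let $x_i\in\mathcal X_i$ be a nearest point to $x$. These points form a sequence of successors, and $\mathcal K(x,k)\le\mathcal K'(x_{i+1},k)$ for $k\in[k_-,k_+]$. The theorem follows with $\eta=\eta_0/(2L)$.
\end{proof}

\section{The multipoint estimate}\label{sec:multi}

In this section and the next, constants do not depend on $b$. We deduce Theorem \ref{thm:multi} from an estimate for the gaps of an arbitrary partition.

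\begin{proposition}\label{prop:gaps}
There are $\epsilon,C>0$, depending only on $\gamma$, with the following property. Let $N\ge2$ and $0=s_0<\dots<s_N=1$. Put $m_j=s_j-s_{j-1}$ and $G_j=\psi([s_{j-1},s_j])$, and let $0<\ell_j\le2m_j$. For each $j$, decide in advance whether $V_j$ is $G_j$ itself, or the arc of the same length adjacent to $G_j$ on the left, or the one on the right. Then
\[
\Prob\big(T<T_0,\ \tau(V_j)<\ell_jT\text{ for all }j\big)\le T_0\,C^N\prod_{j=1}^N(\ell_j/m_j)^{1+\epsilon}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
We may assume that $\mathcal S$ is nonempty and has no vertex of level $1$. At the cost of a factor $2^{|\mathcal S|}$, fix for each $Q\in\mathcal S$ the arc $J_Q$ that makes it bad. Let $a_Q$ be the common endpoint of $3Q$ and $J_Q$. Mark the point $0$ and the endpoints of all the arcs $3Q$ and $J_Q$. The marks cut $\T$ into $N\le4|\mathcal S|$ gaps, of lengths $m_j$.

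Consider the pairs $(Q,\ell)$ where $Q\in\mathcal S$ and $\ell$ is a power of $2$ in $[4|Q|,|\hat Q|/16]$. There are $(R-5)|\mathcal S|$ of them. The number $\ell$ determines the level of $Q$. So, by separation, the arcs $3Q\cup J_Q$ of the pairs with a given $\ell$ are far apart. Call a pair \emph{clear} if no mark lies at a distance in $(\ell,4\ell]$ from $a_Q$.

If a pair is not clear, an arc of length in $(\ell,4\ell]$ starting at $a_Q$ is a union of gaps. Either one of these gaps has length in $[\ell/8,4\ell]$, or the arc contains a dyadic arc of length $\ell/2$ with marks in both halves. Charge the pair to that gap or dyadic arc. A gap is charged at most six times. A dyadic arc is charged at most once, and fewer than $N$ dyadic arcs have marks in both halves. So at most $7N$ pairs are not clear.

A clear pair \emph{uses} the gap $j$ inside $J_Q$ that contains the point at distance $2\ell$ from $a_Q$. This gap has $m_j>3\ell$. The arc from the far end of $3Q$ to the near end of the gap has length at most $3|Q|+\ell<2\ell$. If $|\psi(3Q)|>|\psi(J_Q)|$, the image of this arc is longer than $G_j$. So the arc $V_j$ adjacent to $G_j$ on the side of $Q$ satisfies $\tau(V_j)<2\ell T$.

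For each used gap, take the pair with the smallest $\ell$ that uses it. Choose $V_j$ accordingly and put $\ell_j=2\ell$. At most one pair uses the gap for each value of $\ell$, so at most $1+\log_2(m_j/\ell_j)$ pairs use it in total. For an unused gap take $V_j=G_j$ and $\ell_j=2m_j$. All these choices are deterministic, and
\[
\sum_j\log_2(m_j/\ell_j)\ge(R-5)|\mathcal S|-8N\ge(R-37)|\mathcal S|.
\]
Proposition \ref{prop:gaps} now gives the theorem.
\end{proof}

\section{The gaps of the inverse}\label{sec:gaps}

Here we prove Proposition \ref{prop:gaps}. We first bound the joint density of the points $\psi(s_j)$. We then integrate over these points, one ratio of gap lengths at a time. The constants $\epsilon\le1/12$ and $\kappa\le\epsilon/3$ will be chosen at the end.

\subsection{A density bound}
Let $\mathcal U(s)$ be the event in the proposition, as a function of $s=(s_1,\dots,s_{N-1})$ with the $\ell_j$ fixed. For a fixed realization, the set of $s$ for which it occurs is open. By Fatou's lemma it is enough to bound the average of $\Prob(\mathcal U(s'))$ over small cubes $B$ centred at $s$. We may assume that the gaps $m_j'$ of each $s'\in B$ lie in $[m_j/2,2m_j]$.

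For deterministic points $0=y_0<\dots<y_N=1$, now called \emph{marks}, put $G_j=[y_{j-1},y_j]$ and $r_j=|G_j|$, and define $V_j$ as before. Substitute $s_j'=\phi(y_j)$ and apply (G3) to $y_1,\dots,y_{N-1}$:
\[
\int_B\Prob(\mathcal U(s'))\,ds'=\int\E_y\big[T^{1-N};\ T<T_0,\ (\phi(y_j))_j\in B,\ \tau(V_j)<\ell_jT\ \forall j\big]\,dy .
\]
The map $(T,s')\mapsto(Tm'_j)_j$ has Jacobian $T^{N-1}$. So the integrand on the right equals
\[
\int_0^{T_0}\!\int_B\mathsf p_y(\lambda m')\,ds'\,d\lambda,
\]
where $\mathsf p_y$ is the density of $(\tau(G_j))_j$ under $\E_y$, restricted to the event $\{\tau(V_j)<\ell_jT\ \forall j\}$. We now show that this density exists and bound it.

Tile the interior of $G_j$ by arcs $J_{j,k}$, $k\in\mathbb Z$. The arc $J_{j,k}$ has length $2^{-|k|}r_j/3$, and this is also its distance to the nearer endpoint of $G_j$. For each $j$, some $k_j$ satisfies
\begin{equation}\label{eq:share}
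\tau(J_{j,k_j})\ge\frac{\tau(G_j)}{4(1+k_j^2)}.
\end{equation}
Fix $\mathbf k=(k_j)$ and write $J_j=J_{j,k_j}$. Let $B_j$ be the set of arcs that contain $J_j$ and are contained in $3J_j$. These sets are disjoint, have measure comparable to $1$, and miss the sets $\cone(y_i)$. So the variables $\xi_j=W(B_j)/\m(B_j)^{1/2}$ remain independent standard Gaussians under $\E_y$, and
\[
\tau=e^{\gamma\sum_j\xi_j\varphi_j}\,\tau' .
\]
Here $\tau'$ is independent of $\xi$. The deterministic function $\varphi_j$ is supported in $G_j$, satisfies $0\le\varphi_j\le C$, and is at least $c$ on $J_j$.

Condition on $\tau'$. The mass $\tau(G_j)$ depends only on $\xi_j$ and increases with it. On \eqref{eq:share} its derivative is at least $c\,\tau(G_j)/(1+k_j^2)$. Let $\xi^*$ be the value of $\xi$, if there is one, at which $\tau(G_j)=\lambda m'_j$ for all $j$. The conditional density at $\lambda m'$, restricted also to \eqref{eq:share}, is at most
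\[
\prod_j\frac{C(1+k_j^2)}{\lambda m_j}\,e^{-(\xi^*_j)^2/2},
\]
and it vanishes unless the restrictions hold at $\xi^*$. Now $e^{-a^2/2}\le C\int_{a-1}^{a+1}e^{-t^2/2}dt$ for all $a$. Also, moving each $\xi_j$ by at most $1$ changes $\tau$ by a bounded factor at each point. Hence
\[
\mathsf p_y(\lambda m')\le C^N\sum_{\mathbf k}\E_y[\one_{\mathcal V}]\prod_j\frac{1+k_j^2}{\lambda m_j},\qquad
\mathcal V=\Big\{\tau(V_j)\le C\lambda\ell_j,\ \ \tau(J_j)\ge\frac{c\lambda m_j}{1+k_j^2}\ \ \forall j\Big\}.
\]
It therefore suffices to prove, uniformly in $\lambda>0$ and $\mathbf k$, that
\begin{equation}\label{eq:goal}
\int\E_y[\one_{\mathcal V}]\prod_j\frac1{\lambda m_j}\,dy\le C^Ne^{-c\sum|k_j|}\prod_j(\ell_j/m_j)^{1+\epsilon}.
\end{equation}

\subsection{Change of measure}
We may assume that the $r_j$ are distinct. Let $j^*$ index the longest gap. The other gaps form an arc containing $y_0$. For $j\ne j^*$, let $x_j$ be the endpoint of $G_j$ that is farther from $y_0$ along this arc. These points enumerate $y_1,\dots,y_{N-1}$, and $d(x_i,x_j)\ge\min(r_i,r_j)$. So the sets
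\[
\cone(x_j)\setminus\cone_{r_j}(x_j),\qquad j\ne j^*,
\]
are disjoint. Let $\mathcal C$ be their union, and let $\E^*$ be expectation for the noise $W+\gamma\one_{\mathcal C}\m$. Let $x_{j^*}$ be either endpoint of $G_{j^*}$, and put $H_j=H(x_j,r_j)$ for all $j$.

Apply the Cameron--Martin formula to the remaining sets $\cone_{r_j}(x_j)$. By the disjointness above, it gives $\E_y[F]=\E^*[F\prod_{j\ne j^*}e^{H_j}/r_j]$. So the left side of \eqref{eq:goal} equals
\begin{equation}\label{eq:tilted}
\int\E^*\Big[\one_{\mathcal V}\,e^{-H_{j^*}}\prod_j\mu_j\Big]\prod_{j\ne j^*}\frac{dr_j}{r_j},\qquad \mu_j=\frac{e^{H_j}}{\lambda m_j}.
\end{equation}

Choose dyadic arcs $V_j'\subset V_j$ with $r_j/4<|V'_j|\le r_j/2$. The gaps have disjoint interiors, so a given arc equals $V_j'$ for boundedly many $j$. Lemma \ref{lem:dyadic} provides dyadic arcs $w_j\subset V'_j$ with the following properties:
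\begin{itemize}
\item they contain no marks, and any two are equal or disjoint;
\item each dyadic arc $I$ satisfies $w_j\subset I\subset V_j'$ for boundedly many $j$;
\item $\sum_j\log(r_j/|w_j|)\le CN$.
\end{itemize}
Call $J_j$ and $w_j^\circ$ the \emph{pieces} of $j$. A piece of $j$ lies within distance $r_j$ of $G_j$. Its distance to the marks is at least its length. Put
\[
a_j=\tau(J_j)e^{-H_j},\qquad \tilde a_j=e^{H_j}/\tau(w_j^\circ).
\]
On $\mathcal V$ we have $c/((1+k_j^2)a_j)\le\mu_j\le C(\ell_j/m_j)\tilde a_j$. Writing $\mu_j=\mu_j^{1+\epsilon}\mu_j^{-\epsilon}$, we obtain on $\mathcal V$
\begin{align}
\mu_j&\le C(\ell_j/m_j)^{1+\epsilon}\,\tilde a_j^{1+\epsilon}a_j^\epsilon\,(1+k_j^2),\label{eq:mu1}\\
e^{|\log\mu_j|}&\le C(1+a_j)(1+\tilde a_j)(1+k_j^2).\label{eq:mu2}
\end{align}

\subsection{The tree of gaps}
For $i\ne j^*$, let the \emph{block} of $i$ be the maximal arc that contains $G_i$ and consists of gaps of length at most $r_i$. Let $D_i$ be its length. The block is bounded by two longer gaps, possibly both equal to $G_{j^*}$. The shorter of these is the \emph{parent} $\ip$ of $i$.

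This defines the Cartesian tree of the gaps, rooted at $j^*$. Each vertex has at most two children, and at most $N4^N$ trees can occur. We say that $j$ is \emph{inside} $i$ if $G_j$ lies in the block of $i$, that is, if $j$ is $i$ or a descendant of $i$. Otherwise $j$ is \emph{outside} $i$. An outside gap either bounds the block or lies at distance at least $r_{\ip}$ from it.

Put $L_i=\log(r_{\ip}/r_i)>0$. For a fixed tree, a Jacobian computation gives
\begin{equation}\label{eq:jac}
\prod_{j\ne j^*}\frac{dr_j}{r_j}=r_{j^*}\prod_{i\ne j^*}dL_i\le\prod_{i\ne j^*}dL_i .
\end{equation}

Let $R_i$ be the minimum of $r_{\ip}/4$ and the distance from $x_i$ to the pieces of the indices outside $i$. Let $A_i$ be the set of arcs shorter than $R_i$ that contain all points within distance $2D_i$ of $x_i$. Put
\[
t_i=\m(A_i)=\log_+(R_i/D_i)+O(1),\qquad e_i=|L_i-t_i|,\qquad \mathcal N=N+\sum_j|k_j| .
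\]

\begin{lemma}\label{lem:loss}
We have $\sum_{i\ne j^*}e_i\le C\mathcal N$.
\end{lemma}

\begin{proof}
Since $R_i\le r_{\ip}$,
\begin{equation}\label{eq:split}
L_i=\log\frac{\min(r_{\ip},D_i)}{r_i}+\log_+\frac{r_{\ip}}{\max(R_i,D_i)}+\log_+\frac{R_i}{D_i}.
\end{equation}
The first two terms are nonnegative, and it suffices to bound their sums.

The length $D_i$ is $r_i$ plus the sum of $D_{i'}$ over the children $i'$ of $i$. Hence $D_i/r_i\le3\prod_{i'}\max(1,D_{i'}/r_i)$. On the other hand,
\[
\frac{\min(r_{\ip},D_i)}{r_i}=\frac{D_i/r_i}{\max(1,D_i/r_{\ip})}.
\]
When we multiply over $i$, each maximum in a numerator cancels against a denominator. So the first terms in \eqref{eq:split} sum to at most $N\log3$.

For the second terms, let $\mathcal P$ be the family of dyadic arcs that contain the midpoint of a piece $P$ of some $j$ and have length between $|P|$ and $r_j$. Then $|\mathcal P|\le C\mathcal N$. Suppose $\rho$ is a power of $2$ with
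\[
\max(R_i,D_i)\le\rho\le r_{\ip}/8 .
\]
Then some $j$ outside $i$ has a piece $P$ at distance $R_i$ from $x_i$. Since $x_i$ is a mark, $|P|\le R_i\le\rho$. Either $G_j$ bounds the block, or it is at distance at least $r_{\ip}$ from $x_i$. In both cases $r_j\ge r_{\ip}/2$. So $\mathcal P$ contains an arc of length $\rho$ within $2\rho$ of $x_i$.

Two indices with $D_i\le\rho\le r_{\ip}/8$ for the same $\rho$ cannot be nested, so their points $x_i$ are at least $8\rho$ apart. Thus each arc of $\mathcal P$ serves at most one pair $(i,\rho)$. The second terms in \eqref{eq:split} therefore sum to at most $C\mathcal N$.
\end{proof}

\subsection{Decoupling}
Suppose $j$ is inside $i$. Then every arc of $A_i$ contains the pieces of $j$ and belongs to $\cone_{r_j}(x_j)$. So $e^{H_j}$, $\tau(J_j)$ and $\tau(w_j^\circ)$ depend on the noise in $A_i$ only through the common factor $e^{\gamma W(A_i)}$.

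Suppose $j$ is outside $i$. Then no arc of $A_i$ meets a piece of $j$. No arc of $A_i$ belongs to $\cone_{r_j}(x_j)$ either, because $r_j\ge r_{\ip}$ or $d(x_j,x_i)\ge r_{\ip}$. So these three quantities do not depend on the noise in $A_i$. This has three consequences.
\begin{itemize}
\item The sets $A_i$ are disjoint. Indeed, of two distinct indices one is outside the other, and $A_i\subset\cone_{r_i}(x_i)$.
\item The variables $H_{j^*}$, $a_j$, $\tilde a_j$ and
\[
\varrho_i:=H_i-H_{\ip}-\gamma W(A_i)+(1+\beta)t_i
\]
depend only on the noise off $\bigcup_{i'}A_{i'}$. For $\varrho_i$, note that if $i'\ne i$ then $i$ and $\ip$ are both inside or both outside $i'$.
\item Each $A_i$ is contained in $\mathcal C$ or disjoint from it. It is contained in $\mathcal C$ exactly when some bounding gap $j\ne j^*$ has $x_j$ in the block of $i$.
\end{itemize}
Under $\E^*$, therefore, $\gamma W(A_i)-(1+\beta)t_i$ has the law of $\gamma\mathsf B_{t_i}-(1\pm\beta)t_i$ for one of the two signs. Here $\mathsf B$ is a standard Brownian motion.

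Call $i$ \emph{long} if $A_i\ne\emptyset$. Put $\Delta_i=\log(m_i/m_{\ip})$. Since $H_i-H_{\ip}-\Delta_i=\log\mu_i-\log\mu_{\ip}$, we have
\[
1\le\exp\big(\kappa(|\varrho_i|+|\log\mu_i|+|\log\mu_{\ip}|)\big)\,\exp\big(-\kappa\,|\gamma W(A_i)-(1+\beta)t_i-\Delta_i|\big).
\]
Insert this into \eqref{eq:tilted} for each long $i$. Each $|\log\mu_j|$ occurs at most three times. Use \eqref{eq:mu1} and \eqref{eq:mu2}, drop $\one_{\mathcal V}$, and integrate out the independent variables $W(A_i)$. The expectation in \eqref{eq:tilted} is at most
\begin{equation}\label{eq:factor}
C^N\prod_j(1+k_j^2)^2(\ell_j/m_j)^{1+\epsilon}\cdot\E^*[Z]\cdot\prod_{i\text{ long}}\mathsf G_i(t_i),
\end{equation}
where
\begin{align*}
Z&=e^{-H_{j^*}}\prod_j(1+\tilde a_j)^3\big(a_j^\epsilon+a_j^{2\epsilon}\big)\prod_{i\text{ long}}e^{\kappa|\varrho_i|},\\
\mathsf G_i(t)&=\sum_\pm\E\exp\big(-\kappa\,|\gamma\mathsf B_t-(1\pm\beta)t-\Delta_i|\big).
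\end{align*}

Both drifts are nonzero, because $\beta<1$. Brownian motion with nonzero drift has a bounded Green function, so $\int_0^\infty\mathsf G_i(t)\,dt\le C/\kappa$ for any $\Delta_i$. Independence of increments gives $\mathsf G_i(t)\le Ce^{C\kappa|t-t'|}\mathsf G_i(t')$. If $i$ is not long, then $e_i=L_i$. By Lemma \ref{lem:loss},
\begin{equation}\label{eq:green}
\prod_{i\text{ long}}\mathsf G_i(t_i)\le C^Ne^{C\kappa\mathcal N}\prod_{i\ne j^*}\big(\mathsf G_i(L_i)+e^{-\kappa L_i}\big).
\end{equation}

\subsection{The remaining moment}
We claim that for all small $\epsilon$,
\begin{equation}\label{eq:Z}
\E^*[Z]\le C^N\exp\Big(-(c\epsilon-C\kappa)\sum_j|k_j|\Big),
\end{equation}
with $c,C$ independent of $\epsilon$ and $\kappa$.

We use the oscillations $\omega_I$ of Lemma \ref{lem:osc}. Let $I_j\ni x_j$ be dyadic with $r_j\le|I_j|<2r_j$. Let $I'_j$ be the dyadic arc that contains the midpoint of $J_j$ and has $|J_j|\le|I_j'|<2|J_j|$. Each dyadic arc occurs boundedly many times among these. Let $x'_j$ be an endpoint of $G_j$ nearest to $J_j$. By (G2),
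\begin{align*}
\tilde a_j&\le Y_{w_j}^{-1}\exp\Big(\omega_{I_j}+\sum_{w_j\subset I\subset V_j'}\omega_I\Big),\\
a_j&\le Y_{3J_j}\exp\big(\omega_{I_j}+\omega_{I_j'}+\Xi_j\big),\qquad \Xi_j=H(x'_j,|J_j|)-H(x_j',r_j).
\end{align*}
Arcs contained in $w_j$ or in $3J_j$ contain no marks. So these variables $Y$ have the same laws under $\E^*$ as under $\E$.

Expand $\prod_j(a_j^\epsilon+a_j^{2\epsilon})$ into $2^N$ products $\prod_ja_j^{\epsilon_j}$ with $\epsilon_j\in\{\epsilon,2\epsilon\}$. By H\"older's inequality it suffices to bound the sixth moment of each of the following six factors.
\begin{enumerate}
\item The factor $e^{-H_{j^*}}$. Its sixth moment is at most $CN^C$, because $r_{j^*}\ge1/N$ and the drift is nonnegative.

\item The factor $\prod_j(1+\tilde a_j)^3$. The $Y_{w_j}$ for distinct arcs are independent, and each is repeated boundedly many times. The sums of oscillations involve at most $CN$ dyadic arcs, each boundedly many times. By (G2) and Lemma \ref{lem:osc}, the sixth moment is at most $C^N$.

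\item The factor $\prod_j\exp(\epsilon_j(\omega_{I_j}+\omega_{I'_j}))$. Lemma \ref{lem:osc} gives $C^N$ again.

\item The factor $\prod_jY_{3J_j}^{\epsilon_j}$. These variables are independent with mean $1$, and $6\epsilon_j\le1$. So the sixth moment is at most $1$.

\item The factor $\prod_{i\text{ long}}e^{\kappa|\varrho_i|}$. For long $i$ put $E_i=\cone_{r_i}(x_i)\setminus(\cone_{r_{\ip}}(x_i)\cup A_i)$. Then $\m(E_i)\le e_i+C$. Since $d(x_i,x_{\ip})\le2r_{\ip}$,
\[
|\varrho_i|\le\gamma|W(E_i)|+\omega_{I_{\ip}}+C(1+e_i).
\]
The sets $E_i$ are disjoint. For nested indices the lengths of their arcs lie in disjoint ranges. For other pairs, the two points are at least $r_{\ip}$ apart. By Lemmas \ref{lem:loss} and \ref{lem:osc}, the sixth moment is at most $C^Ne^{C\kappa\mathcal N}$.

\item The factor $\exp(\sum_j\epsilon_j\Xi_j)$. Let $S_j$ be the set of arcs containing $x_j'$ with length in $[|J_j|,r_j)$. Then $\m(S_j)=|k_j|\log2+O(1)$ and $\Xi_j=\gamma W(S_j)-(1+\beta)\m(S_j)+O(1)$. The drift adds at most $\gamma^2\m(S_j)=2\beta\,\m(S_j)$, so
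\[
\E^*\Xi_j\le-(1-\beta)\m(S_j)+C .
\]
An arc meets at most two gaps longer than itself, so it lies in at most two of the sets $S_j$. Thus $\sum_j\epsilon_j\Xi_j$ is Gaussian with variance at most $C\epsilon^2\sum_j\m(S_j)$. Since $\beta<1$, for small $\epsilon$ the sixth moment is at most $C^Ne^{-c\epsilon\sum|k_j|}$.
\end{enumerate}
This proves \eqref{eq:Z}.

Fix such an $\epsilon$. Then take $\kappa$ so small that the factors $e^{C\kappa\sum|k_j|}$ in \eqref{eq:green} and \eqref{eq:Z} use at most half of the decay. What remains absorbs the polynomial factor in \eqref{eq:factor}. Integrate over the $L_i$ using \eqref{eq:jac}, and sum over the trees. This gives \eqref{eq:goal} and completes the proof of Proposition \ref{prop:gaps}. \qed

\part{Open problems and Appendices}\label{part:app}

\section{Further research directions}
\begin{enumerate}
\item \textbf{The converse without regularity.} Suppose $\psi\circ h$ is a welding with positive probability. Must $h$ be a welding? Our proof of Theorem \ref{thm:iff} uses the removability statement (C4), so it does not answer this.
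\item \textbf{Critical case.} At $\gamma=\sqrt2$, is $\psi\circ h$ still almost surely a welding for every welding $h$? H\"older continuity is lost there, and our proof of Theorem \ref{thm:multi} gives no positive $\epsilon$.
\item \textbf{The exponent.} What is the best $\alpha(\gamma)$ in \eqref{eq:main}, and which curves are the worst?
\end{enumerate}

\appendix
\section{Gaussian fields}

For a dyadic arc $I$, let $\omega_I$ be the oscillation of $H(y,r)$ over $y\in9I$ and $|I|/8\le r\le\min(8|I|,1)$.

\begin{lemma}\label{lem:osc}
Let $\mathcal C$ be any deterministic set of arcs, and let $\E^*$ be expectation for the noise $W+\gamma\one_{\mathcal C}\m$. For every finite family $\mathcal P$ of dyadic arcs and every $p>0$,
\[
\E^*\exp\Big(p\sum_{I\in\mathcal P}\omega_I\Big)\le C_p^{|\mathcal P|}.
\]
\end{lemma}

\begin{proof}
Let $F_I$ be the set of arcs of length at least $|I|/8$ with an endpoint in the closure of $9I$. Then $\m(F_I)\le C$. Each difference in the definition of $\omega_I$ has the form $\gamma W(f)+O(1)$ with $|f|\le\one_{F_I}$. So the drift changes $\omega_I$ by a bounded amount, and we may ignore it.

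The increments of $X$ on this box have variance at most $C(d(y,y')+|r-r'|)/|I|$. Dudley's bound gives $\E\omega_I\le C$.

Let $\rho\ge|I|$ be a power of $2$. An arc lies in $F_{I'}$ for boundedly many $I'$ of length $\rho$, and for none if it is shorter than $\rho/8$. Hence
\[
\sum_{|I'|=\rho}\m(F_I\cap F_{I'})\le C|I|/\rho .
\]
Summing over $\rho$ and $I$ gives $\int(\sum_{I\in\mathcal P}\one_{F_I})^2d\m\le C|\mathcal P|$. Up to an error $C|\mathcal P|$, the sum $\sum\omega_I$ is therefore a supremum of centred Gaussian variables with variances at most $C|\mathcal P|$. The lemma follows from the Borell--Tsirelson--Ibragimov--Sudakov inequality \cite{LT}.
\end{proof}

\section{A dyadic tree estimate}

\begin{lemma}\label{lem:dyadic}
Let $\mathcal M\subset\T$ be finite, let $\mathcal W$ be a finite family of dyadic arcs, and put $n=|\mathcal M|+|\mathcal W|$. There are dyadic arcs $w(V)\subset V$, for $V\in\mathcal W$, such that:
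\begin{itemize}
\item they miss $\mathcal M$, and any two are equal or disjoint;
\item each dyadic arc $I$ satisfies $w(V)\subset I\subset V$ for at most two $V$;
\item the number of such pairs $(V,I)$ is at most $4n$.
\end{itemize}
\end{lemma}

\begin{proof}
Add one point of each $V$ to $\mathcal M$. Call a dyadic arc \emph{occupied} if it meets $\mathcal M$, and a \emph{fork} if both of its halves are occupied. There are fewer than $n$ forks.

Start at $V$. If it is a fork, move to its left half, and then keep moving to the right half while the current arc is a fork. The first arc reached that is not a fork is occupied and has exactly one unoccupied half. Let $w(V)$ be that half. It is a maximal unoccupied dyadic arc, so any two of these are equal or disjoint.

An occupied arc visited after the first move determines $V$: ascend while the current arc is a right half, and then ascend once more. So each occupied arc is visited at most twice, and each unoccupied half is used at most twice. Each chain consists of forks and two further arcs, which gives the count.
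\end{proof}

\end{document}
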